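\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\ee}{\mathbb{E}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Characteristic Polynomials of Symmetric Band Matrices]
{On the Second-Order Correlation Function of the Characteristic Polynomial of a Real Symmetric Band Matrix in Arbitrary Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
\textsc{K\"osters} showed that the second-order correlation function of the characteristic polynomial of a real symmetric Wigner matrix has the same bulk scaling limit as for the Gaussian Orthogonal Ensemble. We extend this to band matrices of width $w$ on a $d$-dimensional cube of side $L$. The variance profile need not be regular or normalized, a deterministic potential may be added, and the entries only have to satisfy a fourth moment condition. The result holds throughout the bulk if $w \gg \log L$ for $d=2$, if $w \gg (\log L)^{1/d}$ for $d \geq 3$, and if $w \gg \sqrt{L}$ for $d=1$. The proof is based on a loop model with positive weights.
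\end{abstract}

\maketitle

\section{Introduction}

Averages of products of characteristic polynomials have been studied intensively since \textsc{Keating} and \textsc{Snaith} \cite{KS} used them to model the Riemann zeta-function. For the Gaussian Orthogonal Ensemble (GOE), their bulk asymptotics are due to \textsc{Br\'ezin} and \textsc{Hikami} \cite{BH} and to \textsc{Borodin} and \textsc{Strahov} \cite{BS}. The second-order correlation function
\[
f(\mu,\nu) := \ee \big( \det(X-\mu) \cdot \det(X-\nu) \big)
\]
is then described by
\[
T(x) := \frac12 \Big( \frac{\sin x}{x^3} - \frac{\cos x}{x^2} \Big) \,, \qquad T(0) := \frac16 \,.
\]

Let $f^G$ denote the function $f$ for the Gaussian matrix with the same means and variances as $X$. Following work with \textsc{G\"otze} \cite{GK} on the Hermitian case, \textsc{K\"osters} \cite{Ko} treated real symmetric $N \times N$ Wigner matrices. If the off-diagonal entries have variance $1/N$ and fourth moment $b/N^2$, and the diagonal entries have variance $2/N$, his theorem and the GOE formula give
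\begin{equation}
\label{wigner}
\lim_{N\to\infty} \frac{f\big(\xi+\frac{\mu}{N\varrho},\xi+\frac{\nu}{N\varrho}\big)}{f^G(\xi,\xi)}
= e^{(b-3)/2} \cdot e^{\xi(\mu+\nu)/2\varrho} \cdot 6\,T(\pi(\mu-\nu))
\end{equation}
for $|\xi|<2$, where $\varrho = \frac{1}{2\pi}\sqrt{4-\xi^2}$. Higher orders were obtained in the Hermitian case by \textsc{Shcherbina} \cite{Sh1}.

The function $T$ is expected to govern matrices with a spatial structure as well, as long as they are in the delocalized regime. \textsc{Shcherbina} \cite{Sh2,Sh3} confirmed this for two one-dimensional Gaussian band models with special covariances, and she showed in \cite{Sh3} that the limit changes when the band width is of order $\sqrt N$. Our aim is to treat all dimensions, with general entries and general variances.

Fix $d \geq 1$ and $c_0 \in (0,1)$. Let $V := \{1,\dots,L\}^d$ and $N := L^d$, and let $|x-y|$ be the maximum distance on $V$, regarded either as a box or as a torus. Let $X = (X_{xy})_{x,y \in V}$ be a real symmetric matrix whose entries are independent up to symmetry, and centred off the diagonal. All data may depend on $L$, and limits refer to $L \to \infty$. We assume that for some $w \leq L$, the variances $s_{xy} := \Var X_{xy}$ and the fourth moments satisfy
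\begin{equation}
\label{band}
\frac{c_0}{w^d} \, \one_{\{|x-y| \leq c_0 w\}} \leq s_{xy} \leq \frac{1}{c_0 w^d} \, \one_{\{|x-y| \leq w\}} \,,
\qquad \max_{x \ne y} \ee X_{xy}^4 = o(w^{-d}) \,.
\end{equation}
We say that $\xi \in \mathbb{R}$ lies \emph{in the bulk} if there are $m_x \in \mathbb{C}$ such that, uniformly in $x$,
\begin{equation}
\label{qve}
\frac{1}{m_x} = \xi - \ee X_{xx} - \sum_y s_{xy} m_y + o(1) \,, \qquad \im m_x \geq c_0 \,.
\end{equation}
Up to a sign convention, this is the usual self-consistent equation (see \textsc{Ajanki}, \textsc{Erd\H{o}s} and \textsc{Kr\"uger} \cite{AEK}). We define real numbers $\alpha,\varrho$ by $N^{-1}\sum_x m_x = \alpha + i\pi\varrho$. In the standard case where $\ee X_{xx} = 0$ and $\sum_y s_{xy} = 1+o(1)$, each $\xi \in (-2,2)$ lies in the bulk if $c_0$ is small, with $m_x = \frac12(\xi + i\sqrt{4-\xi^2})$. Then $\alpha = \xi/2$, and $\varrho$ is the semi-circle density.

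\begin{theorem}
\label{main}
Assume \eqref{band}, let $\xi$ lie in the bulk, and suppose that
\begin{equation}
\label{width}
\frac{w}{\sqrt L} \to \infty \quad (d=1), \qquad
\frac{w}{\log L} \to \infty \quad (d=2), \qquad
\frac{w^d}{\log L} \to \infty \quad (d \geq 3).
\end{equation}
Then, for all $\mu,\nu \in \mathbb{R}$,
\begin{equation}
\label{limit}
\frac{f\big(\xi+\frac{\mu}{N\varrho},\xi+\frac{\nu}{N\varrho}\big)}{f(\xi,\xi)}
= e^{\alpha(\mu+\nu)/\varrho} \cdot 6\,T(\pi(\mu-\nu)) + o(1) \,.
\end{equation}
Moreover, with $\kappa_{xy} := \ee X_{xy}^4 - 3s_{xy}^2$,
\begin{equation}
\label{cumulant}
\log \frac{f(\xi,\xi)}{f^G(\xi,\xi)} = \frac12 \sum_{x \ne y} \kappa_{xy} |m_x m_y|^2 + o\Big( N w^d \max_{x \ne y} |\kappa_{xy}| \Big) \,.
\end{equation}
\end{theorem}

For a Wigner matrix we have $w=L$, and \eqref{limit} and \eqref{cumulant} combine to \eqref{wigner}. The theorem also covers off-diagonal entries that are random signs, or that are diluted to a mean degree growing arbitrarily slowly.

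By \cite{Sh3}, the condition for $d=1$ cannot be relaxed. For $d \geq 2$ we fall short of the expected conditions, which are $w^2/\log L \to \infty$ for $d=2$ and $w \to \infty$ for $d \geq 3$. In both cases the loss is one factor $\log L$ in $w^d$. For comparison, eigenvector delocalization was proved by \textsc{Yau} and \textsc{Yin} \cite{YY} for $d=1$ and $w \geq L^{1/2+\eps}$, by \textsc{Dubova}, \textsc{Yang}, \textsc{Yau} and \textsc{Yin} \cite{DYYY} for $d \geq 3$ and $w \geq L^\eps$, and by \textsc{Lai} and \textsc{Yang} \cite{LY} for $d=2$ and $w \geq (\log L)^{1+\eps}$. We do not use these results. They concern typical matrices, whereas $f$ may be dominated by very atypical ones.

The generating function of \cite{Ko} relies on the exchangeability of the indices, and the transfer operators of \cite{Sh3} on a one-dimensional structure. In Section~2 we expand $f$ instead in loops weighted by matching polynomials. Sections~3 and~4 contain local estimates, Section~5 establishes long-range order, and Section~6 identifies the limit. The link between random determinants and matching polynomials goes back to \textsc{Godsil} and \textsc{Gutman} \cite{GG}. Long-range order in related fermionic models was proved by \textsc{Salmhofer} and \textsc{Seiler} \cite{SS} by reflection positivity, which is not available here. We colour the loops and study one colour at a time, a discrete counterpart of the embedding of abelian models into $O(n)$ models (see e.g.\ \textsc{Patrascioiu} and \textsc{Seiler} \cite{PS}).

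\section{The Loop Expansion}

Constants $c,C>0$ depend only on $d$ and $c_0$ unless indicated otherwise, and $L$ is large in terms of all fixed parameters. Split $\{1,\dots,L\}$ into $\ell$ intervals with lengths between $\lfloor c_0w/6 \rfloor$ and twice this number, and put $W := \lfloor c_0w/6 \rfloor^d$. This divides $V$ into \emph{blocks} $V_a$, $a \in \Lambda := \{1,\dots,\ell\}^d$, with $W \leq |V_a| \leq CW$. Set
\[
\Omega(a,K) := \bigcup_{|b-a| \leq K} V_b \,, \qquad U_a := \Omega(a,1) \,.
\]
Then $s_{xy} \leq C/W$ always, $s_{xy} \geq c/W$ for $x,y \in U_a$, and $s_{xy}=0$ between blocks at distance greater than $C$. Each case of \eqref{width} implies $\log N = o(W)$. All estimates will be uniform in the blocks involved.

Write $m_x = \alpha_x + i\rho_x$, $\rho(U) := \sum_{x \in U} \rho_x$, $\zeta_x := \xi - \ee X_{xx}$ and $S := (s_{xy})$. By \eqref{qve}, we have $c \leq |m_x| \leq C$, $|\zeta_x| \leq C$ and
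\begin{equation}
\label{qve2}
(S\rho)_x = \rho_x |m_x|^{-2} + o(1) \,, \qquad \zeta_x - \sum_y s_{xy}\alpha_y = \alpha_x |m_x|^{-2} + o(1) \,.
\end{equation}
The stochastic matrix $P_{xy} := s_{xy}\rho_y/(S\rho)_x$ is reversible with respect to the weights $\varpi_x := \rho_x (S\rho)_x \in [c,C]$.

For $B \subset V$ and $z \in \mathbb{C}^V$, the \emph{matching polynomial} is
\[
M_B(z) := \sum_{\mathcal{M}} \ \prod_{\{x,y\} \in \mathcal{M}} (-s_{xy}) \prod_{x \in B \text{ unmatched}} z_x \,,
\]
where $\mathcal{M}$ runs over all families of disjoint pairs in $B$. Put $\partial_x := \partial/\partial z_x$, so that $\partial_x M_B = \one_{\{x \in B\}} M_{B \setminus x}$. Paths are directed and self-avoiding, and may consist of one vertex. For a path or cycle $\gamma$, let $s(\gamma)$ be the product of the $s_{xy}$ over its edges. We use three facts from \textsc{Heilmann} and \textsc{Lieb} \cite{HL}:
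\begin{align}
\label{rec}
\one_{\{x \in B\}} M_B &= \Big( z_x - \sum_y s_{xy} \partial_y \Big) \partial_x M_B \,, \\
\label{cd}
\partial_x M_B \cdot \partial_y M_B - M_B \cdot \partial_x \partial_y M_B &= \sum_{\gamma \subset B,\ \gamma: x \to y} s(\gamma) \, M_{B \setminus \gamma}^2 \,,
\end{align}
and $M_B(z) \ne 0$ if $\im z_x < 0$ for all $x$. By the last fact, $|M_B(\zeta - ih)|$ is nondecreasing in each $h_x \geq 0$. As $f$ is continuous, we may perturb $\xi$ so that $M_B(\zeta) \ne 0$ for all $B$. Then $M_B(\zeta - ih) \ne 0$ for all $h \geq 0$.

A \emph{configuration} $\sigma$ is a family of vertex-disjoint points, pairs and loops in $V$. A point $x$ has weight $s_{xx}$, and a pair $\{x,y\}$ has weight $\Var(X_{xy}^2)$. A \emph{loop} is an oriented cycle $\gamma$ with at least three vertices and a colour $1$ or $2$; its weight is $s(\gamma)$. Let $\wt(\sigma)$ be the product of these weights, and let $B = B(\sigma)$ be the set of uncovered vertices.

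\begin{lemma}
\label{expansion}
We have $f(\xi+\mu,\xi+\nu) = \sum_\sigma \wt(\sigma) \, M_B(\zeta+\mu) \, M_B(\zeta+\nu)$.
\end{lemma}

\begin{proof}
Expand $\det(\xi+\mu-X)$ over permutations, and split each $X_{xx}$ and each $X_{xy}^2$ into its mean and its centred part. This gives a sum over disjoint families of points, pairs and unoriented cycles of length at least three. They carry the factors $\ee X_{xx} - X_{xx}$, $s_{xy} - X_{xy}^2$ and $-2\prod X_{xy}$, and the uncovered set $B$ contributes $M_B(\zeta+\mu)$. A family is determined by the set of matrix entries occurring in it, so different families give orthogonal terms. The factor $4$ in the second moment of a cycle accounts for its orientation and its colour.
\end{proof}

For $A \subset V$, let $Z_A(z) := \sum \wt(\sigma) |M_B(z)|^2$, where $\sigma$ runs over the configurations in $A$ and $B$ is the uncovered part of $A$.

\begin{lemma}
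\label{apriori}
For all $A$, $a$ and $z$, we have $\sum_{x \in A \cap V_a} Z_{A \setminus x}(z) \leq CW Z_A(z)$. This remains true if only one colour is allowed.
\end{lemma}

\begin{proof}
Let $\sigma$ be a configuration in $A \setminus x$ with $n$ loop edges inside $V_a$. If $n \geq 1$, insert $x$ into one of these edges, giving each choice the share $1/n$. A resulting configuration arises in at most $n+1$ ways. If $n=0$ and $\sigma$ has at most one point in $V_a$, add the point $x$. Otherwise form a triangle from $x$ and two points in $V_a$. In the last two cases the result arises in at most three ways. In each case $B$ is unchanged and the weight is multiplied by at least $c/W$.
\end{proof}

For real functions of $\sigma$, put $\la F,G \ra := Z_V(\zeta)^{-1} \sum_\sigma \wt(\sigma) F(\sigma) G(\sigma)$. We write $M$ for $\sigma \mapsto M_{B(\sigma)}$ and $\partial_I := \prod_{x \in I} \partial_x$. In scalar products, all polynomials are evaluated at $\zeta$. Since $\|\partial_I M\|^2 = Z_{V \setminus I}(\zeta)/Z_V(\zeta)$, Lemma~\ref{apriori} gives
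\begin{equation}
\label{norms}
\sum_{x \in V_a} \|\partial_x \partial_I M\|^2 \leq CW \|\partial_I M\|^2 \,.
\end{equation}

Let $\PP$ be the probability measure proportional to $\wt(\sigma) M_B(\zeta)^2$, with expectation $\EE$. Given $a$ and $K$, define $\PP_K$ in the same way using $|M_B(z)|^2$, where
\begin{equation}
\label{field}
z := \zeta - i (K/W) \one_{\Omega} \,, \qquad \Omega := \Omega(a,K) \,.
\end{equation}
Taylor expansion and \eqref{norms} show that $Z_V(z) \leq C_K Z_V(\zeta)$. By the monotonicity of $|M_B|$, it follows that
\begin{equation}
\label{compare}
\PP \leq C_K \PP_K \,, \qquad \PP_K \leq C_K \PP_{2K} \,.
\end{equation}
The same holds on any subset of $V$, and with one colour.

We now mark some places where loops can be cut and reconnected without creating cycles of length one or two. Put $\lambda_a := 16 \lambda W/\rho(U_a)^2$, where $\lambda > 0$ is a small constant. Give each loop vertex a \emph{star} with probability $1/2$, independently. Consider a loop edge $xy$ such that $x$ and $y$ have stars, while the vertex before $x$ and the vertex after $y$ do not. Independently for each such edge, declare it an \emph{$a$-junction} with probability $\lambda_a \one_{\{x,y \in U_a\}}/s_{xy}$, these events being disjoint for different $a$. We include these choices in $\sigma$ and their probabilities in $\wt(\sigma)$. Thus every $a$-junction has weight $\lambda_a$.

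Let $n_a^{(i)}$ be the number of $a$-junctions of colour $i$, and set
\[
n_a := n_a^{(1)} + n_a^{(2)} \,, \qquad \beta_a := n_a^{(1)}/n_a \quad (0/0 := 0) \,.
\]
Cutting all junctions produces paths called \emph{segments}, and cutting only the $a$-junctions produces \emph{$a$-excursions}. These paths have at least three vertices, and reversing one preserves its weight. After cutting, we may join the ends at $a$-junctions to the starts at $a$-junctions by any bijection, and colour the resulting loops in any way. This changes neither the weight nor $B$.

Consequently, given the uncoloured $a$-excursions and $n = n_a$, the permutation joining them has probability $2^{\#\text{cycles}}/(n+1)!$. Direct counting gives:
\begin{itemize}
\item[(E1)] The number $n_a^{(1)}$ is uniform on $\{0,\dots,n\}$.
\item[(E2)] Removing the loop through a uniformly chosen $a$-junction leaves $k$ excursions with probability $2(k+1)/(n(n+1))$, $0 \leq k < n$.
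\end{itemize}
In both cases, the corresponding subset of the excursions is uniformly distributed given its size.

\section{Estimates for Matching Polynomials}

For a path $\gamma \subset B$, put $q(\gamma) := s(\gamma) |M_{B \setminus \gamma}/M_B|^2$, and let $q(U,U')$ be the sum of $q(\gamma)$ over all paths from $U$ to $U'$. Put $g_x := \partial_x M_B/M_B$. The following lemma is deterministic, and it assumes nothing about $B$ outside $\Omega$.

\begin{lemma}
\label{matching}
Let $K$ be a sufficiently large constant, let $z$ be as in \eqref{field}, and put $\Omega' := \Omega(a,K-\sqrt K)$.
\begin{itemize}
\item[(a)] For every $B$, we have $|g_x| \geq c$ on $B \cap \Omega'$, and $q(U_a,U_a) \leq CW^2$.
\item[(b)] If $|\Omega \setminus B| \leq W/K$, then $|g_x - m_x| \leq CK^{-1/16}$ on $B \cap \Omega'$.
\item[(c)] If $|\Omega \setminus B| \leq W/K$, then the paths with at least four vertices contribute at least $c_K W^2$ to $q(V_a,V_a)$.
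\end{itemize}
\end{lemma}

\begin{proof}
(a) Let $v := \im g$ and $x \in B$, and let primes on $g,v$ refer to $B \setminus x$. By \eqref{rec}, $1/g_x = z_x - (Sg')_x$, so $v_x = |g_x|^2 (-\im z_x + (Sv')_x)$. Iteration gives
\begin{equation}
\label{ward}
v_x = (K/W) \, q(x,\Omega) \,.
\end{equation}
In particular $v \geq 0$, and $v > 0$ on $B \cap \Omega$. By \eqref{cd}, $|g_x||g_y - g_y'| \leq q(x,y)$, whence
\begin{equation}
\label{cavity}
\frac1W \sum_{y \in \Omega} |g_y - g_y'| \leq \frac{v_x}{K|g_x|} \leq \frac1K \,, \qquad
\sum_{y \in \Omega} s_{xy} v_y \leq \frac{v_x}{|g_x|^2} \Big( 1 + \frac{C|g_x|}{K} \Big) \,.
\end{equation}
For $x \in V_b \subset \Omega$, the last sum is at least $c$ times the mean of $v$ over $V_b$. Solving for $v_x$ and summing over $x$, we obtain
\begin{equation}
\label{gbound}
\sum_{x \in V_b} \min(|g_x|^2, K|g_x|) \leq CW \,, \qquad\text{hence}\qquad \sum_{x \in V_b} |g_x| \leq CW \,.
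\end{equation}
Call $x$ \emph{inner} if $s_{xy}=0$ for all $y \notin \Omega$. For inner $x \in B$ we get
\begin{equation}
\label{approx}
1/g_x = \zeta_x - (Sg)_x + O(1/K) = O(1) \,.
\end{equation}
Together with \eqref{ward} and \eqref{gbound}, this proves (a).

(b) Let $\eps := K^{-1/4}$ and $B' := \{x \in B \cap \Omega : |g_x| \leq 1/\eps\}$. Put $p_x := \one_{B'}(x) (g_x-m_x)/\rho_x$ and $r_x := |p_x|^2$, and denote means over $V_b$ by $\bar p_b$ and $\bar r_b$. By \eqref{gbound}, $\bar r_b \leq C$ and $\sum_{x \in V_b \setminus B'} (1+|g_x|) \leq C\eps W$ for $V_b \subset \Omega$. Subtracting \eqref{approx} from \eqref{qve} therefore gives
\begin{equation}
\label{diff}
1/m_x - 1/g_x = \rho_x |m_x|^{-2} (Pp)_x + O(\eps) \qquad (x \in B \text{ inner}) \,.
\end{equation}
For inner $x \in B'$, this reads $(Pp)_x = \overline{m_x} \, p_x/g_x + O(\eps)$. Moreover, $|\overline{m_x}/g_x - 1| \geq c$, because $\im(1/g_x) \leq 0$ and $\im (1/\overline{m_x}) \geq c$. With
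\[
\Delta_x := \sum_y P_{xy} |p_y - (Pp)_x|^2 = (Pr)_x - |(Pp)_x|^2 \,,
\]
it follows for these $x$ that
\begin{equation}
\label{two}
|m_x/g_x|^2 \, r_x = (Pr)_x - \Delta_x + O(\eps) \,, \qquad |p_x - (Pp)_x| \geq c|p_x| - C\eps \,.
\end{equation}

By \eqref{cavity}, $u := v/\rho$ satisfies $(Pu)_x \leq (1+C\eps) |m_x/g_x|^2 u_x$ at inner points of $B'$. For real $\psi$ supported on these points, the inequality $2\psi_x\psi_y \leq \psi_x^2 u_y/u_x + \psi_y^2 u_x/u_y$ yields
\[
\sum_{x,y} \varpi_x P_{xy} \psi_x \psi_y \leq (1+C\eps) \sum_x \varpi_x |m_x/g_x|^2 \psi_x^2 \,.
\]
Take $\psi = \phi r$, where $\phi$ is constant on blocks and supported on inner points. By \eqref{two},
\begin{equation}
\label{cacc}
\sum_x \varpi_x \phi_x^2 r_x \Delta_x \leq \frac12 \sum_{x,y} \varpi_x P_{xy} (\phi_x - \phi_y)^2 r_x r_y + C\eps \sum_x \phi_x^2 r_x \,.
\end{equation}

We claim that the mean of $r_x\Delta_x$ over an inner block $V_b$ is at least $c\bar r_b^2 - C\eps$. Let $\Sigma := \bar r_b - |\bar p_b|^2$, so that $\Delta_x \geq c(\Sigma + |\bar p_b - (Pp)_x|^2)$. Fix a small constant $c_1$. If $\Sigma \geq c_1 \bar r_b$, the claim is immediate. Otherwise, half of the $x \in V_b$ satisfy $|p_x - \bar p_b|^2 \leq 2c_1 \bar r_b$. For these $x$ we have $r_x \geq \bar r_b/4$ and, by \eqref{two}, $|\bar p_b - (Pp)_x| \geq c \bar r_b^{1/2} - C\eps$. This proves the claim. Hence \eqref{cacc} implies
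\[
\sum_b \phi_b^2 \bar r_b^2 \leq C \sum_{|b-b'| \leq C} (\phi_b - \phi_{b'})^2 \, \bar r_b \bar r_{b'} + C\eps \sum_b \phi_b^2 \,.
\]
For $|b_0 - a| \leq K - \sqrt K + C$, choose $\phi_b := (e^{-\kappa|b-b_0|} - e^{-\kappa\sqrt K/2})_+$. In the sum above, $|\phi_b - \phi_{b'}| \leq C\kappa (\min(\phi_b,\phi_{b'}) + e^{-\kappa \sqrt K/2})$. For a small constant $\kappa$, the first term on the right can thus be absorbed, up to an error $CK^d e^{-\kappa\sqrt K}$. We get $\bar r_{b_0}^2 \leq C\eps$. Hence $|Pp| \leq C\eps^{1/4}$ on $\Omega'$, and (b) follows from \eqref{diff}.

(c) We have $|\Omega \setminus \Omega'| \leq CK^{-1/2}|\Omega'|$. By \eqref{ward}, \eqref{gbound}, (b) and the symmetry of $q$,
\[
q(\Omega',\Omega') \geq q(\Omega',\Omega) - q(\Omega \setminus \Omega',\Omega) \geq c_K W^2 \,.
\]
Call a path from $\Omega'$ to $\Omega'$ \emph{short} if it has at most $W/4$ vertices in $\Omega'$. Every other such path has $\lfloor W/4 \rfloor$ short initial pieces. If $\gamma$ ends at $x \in \Omega'$, its continuations ending in $\Omega$ have total weight at most $CWq(\gamma)$, by \eqref{ward} and (a) for the set $(B \setminus \gamma) \cup \{x\}$. So the short paths carry a fixed fraction of $q(\Omega',\Omega')$.

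Extend each short path at both ends to $V_a$, by between $2$ and $C_K$ steps through prescribed adjacent blocks of $\Omega'$. In each step there are at least $W/2$ free vertices, and by (a) each of them multiplies the weight by at least $c/W$. Any path is obtained at most $C_K$ times. This proves (c).
\end{proof}

\section{Local Properties of the Loops}

In this section $K$ is a large constant. The probabilistic statements hold, with the same proofs, if a bounded number of vertices is deleted from $V$.

We call $a$ \emph{$\delta$-rich in colour $i$} if, for all $b,b'$ at distance at most $1$ from $a$, there are at least $\delta W$ segments of colour $i$ that lie in $V_a$, start at a $b$-junction and end at a $b'$-junction.

\begin{lemma}
\label{rich}
For every $\eps > 0$ there is $\delta = \delta(\eps,K) > 0$ such that, under $\PP$ and under $\PP_K$, the following holds with probability at least $1 - e^{-\delta W}$. Points and pairs cover fewer than $\eps W$ vertices of $\Omega$, and $a$ is $\delta$-rich in each colour that covers at least $\eps W$ vertices of $\Omega$.
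\end{lemma}

\begin{proof}
By \eqref{compare} we may work with $\PP_{2K}$. Then $|g_x| \geq c$ on $B \cap \Omega$ by Lemma~\ref{matching}(a). By Lemma~\ref{apriori} and \eqref{band}, the probability that at least $k$ points and pairs meet $\Omega$ is at most $(o(W))^k/k!$. This proves the first assertion.

For the second, we sum out stars, junctions and orientations. A \emph{$k$-run} consists of $k$ consecutive vertices of a loop, all in one block, together with a direction. Fix a colour, and let $N_k(b)$ count its $k$-runs in $V_b \subset \Omega$. We show that for $k \leq 4$, $|b-b'| = 1$, any $\eps>0$ and $\delta$ small in terms of $\eps$, the events
\[
\{N_k(b) \geq \eps W,\ N_{2k}(b) \leq \delta W\} \quad\text{and}\quad \{N_2(b) \geq \eps W,\ N_1(b') \leq \delta W\}
\]
have probability exponentially small in $W$.

For the first event, choose two $k$-runs in $V_b$ with last vertices $x,x'$, followed by $y,y'$. We require that $y,y'$ lie in a common block, and that $x,x'$ are not within $4k$ steps on one loop. There are at least $c\eps^2W^2$ choices. Replace the edges $xy,x'y'$ by $xx',yy'$. This multiplies the weight by at least $c$, changes the numbers of runs by at most $C$, and makes $xx'$ the middle of a $2k$-run. It can thus be undone in at most $CW N_{2k}(b)$ ways. For the events $\mathcal{A}_j := \{N_k(b) \geq \eps W - Cj,\ N_{2k}(b) \leq \delta W + Cj\}$, we get
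\[
\PP_{2K}(\mathcal{A}_j) \leq C\delta\eps^{-2} \, \PP_{2K}(\mathcal{A}_{j+1}) \leq \tfrac12 \, \PP_{2K}(\mathcal{A}_{j+1}) \qquad (j \leq \delta W) \,,
\]
which gives the claim.

On the second event, we may now assume that $V_{b'}$ contains $cW$ vertices of $B$, or $cW$ interior vertices of $4$-runs of the other colour. Insert such a vertex into a $2$-run in $V_b$; in the latter case, join its two former neighbours. There are at least $c\eps W^2$ choices. In the former case the weight is multiplied by at least $c/W$, and there are at most $N_1(b')$ inverse moves. In the latter case these numbers are $c$ and $CWN_1(b')$. The same iteration applies.

Using these two statements finitely often, we see that a colour covering $\eps W$ vertices of $\Omega$ has $c_{\eps,K}W$ disjoint $7$-runs in $V_a$, apart from an exponentially unlikely event. Restore the orientations, stars and junctions. Independently and with probability at least $c$, each of these runs gets stars exactly in positions $2,3,5,6$, a $b$-junction as its second edge and a $b'$-junction as its fifth edge. Hoeffding's inequality completes the proof.
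\end{proof}

\begin{lemma}
\label{creation}
Conditionally on the loops of colour $1$, the event $\{|\Omega \setminus B| \leq W/K,\ n_a^{(2)} \leq \eps W\}$ has $\PP$-probability at most $C_K(\eps + 1/W)$.
\end{lemma}

\begin{proof}
The conditional law is the model with one colour on the remaining vertices. By \eqref{compare}, it suffices to treat the corresponding measure $\PP_K$. To a configuration in the event, add a path in $B$ from $V_a$ to $V_a$ with at least four vertices, and close it by an $a$-junction. By Lemma~\ref{matching}(c), the weight factors add up to at least $(\lambda_a/16) \, c_K W^2 \geq c_K' W$.

The new junction determines the move, and its loop contains all but at most $\eps W$ of the $a$-junctions of colour $2$. With one colour, the excursions are joined by a uniform permutation. In such a permutation, the expected number of elements in cycles of any given length is at most $1$. Hence the expected number of inverse moves is at most $\eps W + 1$.
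\end{proof}

Let $n_a' \leq n_a$ be the number of $a$-excursions whose second vertex lies in $U_a$. If $n_a' < \delta W$, then $a$ is $\delta$-rich in neither colour. Lemmas~\ref{rich} and~\ref{creation} therefore give
\begin{equation}
\label{many}
\lim_{\delta \to 0} \limsup_{L \to \infty} \max_a \PP(n_a' < \delta W) = 0 \,.
\end{equation}

A \emph{test function} is a function $\Phi(\sigma)$ of size $O(1)$ that changes by $O(1/W)$ when a vertex is inserted into a loop without altering the junctions.

\begin{lemma}
\label{isometry}
Let $\Phi$ be a test function, and let $F = \partial_I M$ and $G = \partial_{I'} M$ with $|I|$ and $|I'|$ bounded. Then, uniformly in $a,I,I'$,
\[
\frac1W \sum_{x \in V_a} \big| \la \partial_x F, \Phi \, \partial_x G \ra - |m_x|^2 \la F, \Phi G \ra \big| \leq o(1) \, \|F\| \, \|G\| \,.
\]
\end{lemma}

\begin{proof}
Let $\psi : V_a \to [-1,1]$ be arbitrary, and put $\bar t := W^{-1} \sum_x \psi_x |m_x|^2$. Define
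\[
t := \frac{1}{W n_a'} \sum \frac{2 \psi_x s_{yy'}}{s_{yx} s_{xy'}} \,,
\]
where the sum is over the $a$-excursions whose first three vertices $y,x,y'$ are such that $x \in V_a$, $y' \in U_a$, and $y'$ has no star. Put $t := 0$ if $n_a' = 0$. Note that $|t| \leq C$.

For $x \in B \cap V_a$, let $\sigma^x$ arise from $\sigma$ by inserting $x$, without a star, after the first vertex of one of the excursions counted by $n_a'$. This preserves $n_a'$ and all junctions. For any function $H$, we have
\begin{equation}
\label{insert}
\sum_\sigma \wt(\sigma) \, t(\sigma) H(\sigma) = \frac1W \sum_{x \in V_a} \psi_x \sum_{\sigma :\, x \in B,\ n_a' > 0} \wt(\sigma) H(\sigma^x) \,,
\end{equation}
where $H(\sigma^x)$ is averaged over the $n_a'$ choices. We claim that $t - \bar t \to 0$ in $\PP$-probability, uniformly in $\psi$. We show this first when there are few loops near $a$, and then reduce the general case to this one.

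Fix $\eta > 0$. By Lemma~\ref{matching}(b), we can choose $K$ such that $|\Omega \setminus B| \leq W/K$ implies $|W^{-1} \sum_x \psi_x |g_x|^2 - \bar t| \leq \eta$. Let $\eps$ be small in terms of $K$. By Lemma~\ref{rich}, the event $\mathcal{B} := \{n_a \leq \eps W,\ |\Omega \setminus B| > W/K\}$ is exponentially unlikely. The same lemma on $V \setminus x$ and Lemma~\ref{apriori} give $\EE_K [\one_{\mathcal{B}} W^{-1} \sum_{x \in V_a} |g_x|^2] \to 0$. Put
\[
H := \one_{\{\eps^3 W \leq n_a' \leq n_a \leq \eps W\}} \cdot \operatorname{sgn}(t - \bar t) \cdot (|t - \bar t| - 2\eta)_+ \,.
\]
Then $H(\sigma^x) = H(\sigma) + O_\eps(1/W)$, and \eqref{insert} for $H |M_B(z)|^2$ yields
\[
2\eta \, \EE_K |H| \leq \EE_K [(t - \bar t) H] \leq \eta \, \EE_K |H| + o(1) \,.
\]
So the event $\mathcal{A} := \{\eps^3 W \leq n_a' \leq n_a \leq \eps W,\ |t - \bar t| > 3\eta\}$ satisfies $\PP_K(\mathcal{A}) \to 0$.

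Now let $\mathcal{A}' := \{n_a' \geq \eps W,\ |t - \bar t| > 4\eta\}$. This event is determined by the uncoloured $a$-excursions. Given these, remove the loop through a random $a$-junction. By (E2), with probability at least $c_\eps$, a uniform sample of between $\eps W/2$ and $\eps W$ excursions remains. Since $t$ is a ratio of two sums of bounded terms over the excursions, Chebyshev's inequality shows that we then pass from $\mathcal{A}'$ to $\mathcal{A}$ with probability $1-o(1)$. Conversely, by Lemma~\ref{matching}(a), the loops with a distinguished $a$-junction that can be added to a configuration have total weight factor at most $2\lambda_a q(U_a,U_a) \leq CW$. Hence $c_\eps W \PP_K(\mathcal{A}') \leq CW \PP_K(\mathcal{A})$. The claim follows from \eqref{compare} and \eqref{many}.

The claim on $V \setminus I$ gives $\|(t - \bar t) F\| = o(1) \|F\|$. Likewise, \eqref{many} on $V \setminus (I \cup \{x\})$ gives $\|\one_{\{n_a' = 0\}} \partial_x F\| = o(1) \|\partial_x F\|$. Applying \eqref{insert} to $F\Phi G$ and using \eqref{norms}, we obtain
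\[
\frac1W \sum_{x \in V_a} \psi_x \la \partial_x F, \Phi \, \partial_x G \ra = \bar t \, \la F, \Phi G \ra + o(1) \|F\| \|G\| \,.
\]
A suitable choice of signs $\psi_x$ completes the proof.
\end{proof}

\section{Long-Range Order}

We regard a cube $Q \subset \Lambda$ as a nearest-neighbour graph without periodic edges, each edge being directed along a positive coordinate axis. Let $R = R_Q(a,b)$ be the effective resistance between $a \ne b$. It is classical (see e.g.\ \textsc{Lyons} and \textsc{Peres} \cite[Chapter~2]{LP}) that $R \geq c$ and
\begin{equation}
\label{resistance}
R = |a-b| \quad (d=1), \qquad R \leq C \log N \quad (d=2), \qquad R \leq C \quad (d \geq 3).
\end{equation}
In particular, $R = o(W)$.

\begin{lemma}
\label{flow}
Attach integers $0 \leq r_e \leq CW$ to the edges of $Q$, and put
\[
Y(\varphi) := \sum_{k :\, \dv k = \varphi} \ \prod_e \binom{r_e}{k_e} \qquad (\varphi \in \mathbb{Z}^Q) \,,
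\]
where $k$ runs over the integer flows. Let $Y^*(\varphi)$ be the part of the sum in which $\delta W \leq k_e \leq r_e - \delta W$ for all $e$. Then
\[
\sqrt{Y(\varphi + \one_a - \one_b) \, Y(\varphi - \one_a + \one_b)} \geq (1 - C_\delta R/W) \, Y^*(\varphi) \,.
\]
\end{lemma}

\begin{proof}
Constants may depend on $\delta$. Extend the binomial coefficients by the Gamma function. The second derivative of $\log \binom{r_e}{k}$ in $k$ is at most $-c/W$ on $[0,r_e]$, and at least $-C/W$ at distance $\delta W/2$ or more from the end points. Let $\theta$ be the unit current from $a$ to $b$, so that $|\theta_e| \leq 1$ and $\sum_e \theta_e^2 = R$. Let $Y_\pm$ be obtained from $Y^*(\varphi)$ by replacing each factor with $\binom{r_e}{k_e \pm \theta_e}$. By the Cauchy--Schwarz inequality,
\[
\sqrt{Y_+ Y_-} \geq e^{-CR/W} Y^*(\varphi) \,.
\]
As $\log N = o(W)$, it suffices to show that $Y_\pm \leq (1 + e^{-cW})^{CN} \, Y(\varphi \pm (\one_a - \one_b))$.

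The lattice of integer circulations on $Q$ has a basis of boundaries of unit squares. Indeed, starting from the comb spanning tree, one can add the other edges one at a time so that each completes a square. Thus $Y_\pm$ is a sum over flows equal to a fixed integer flow plus a combination of these squares, with each coefficient ranging over a coset of $\mathbb{Z}$. We replace the cosets by $\mathbb{Z}$ one at a time, each time relaxing the constraints on the four edges of the square by $2$. An edge is affected at most $2d$ times.

With the other coefficients fixed, the weight is proportional to a product $\omega(h)$ of four binomial coefficients, and the constraints confine $h$ to an interval $I$. Put $I_j := I + [-j,j]$. We need, for any real $\vartheta$,
\begin{equation}
\label{round}
\sum_{h \in (\mathbb{Z}+\vartheta) \cap I} \omega(h) \leq (1 + e^{-cW}) \sum_{h \in \mathbb{Z} \cap I_2} \omega(h) \,.
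\end{equation}
Let $I_\infty$ be the interval on which the four lower entries lie in $[0,r_e]$, and let $h_0$ maximize the log-concave function $\omega$ there. If $h_0 \notin I_1$, then \eqref{round} follows by rounding towards $h_0$. If $h_0 \in I_1$, moving points towards $h_0$ shows that the sum over $\mathbb{Z} \cap I_\infty \setminus I_2$ is at most that over $(\mathbb{Z}+\vartheta) \cap I_\infty \setminus I_1$. Also, the right-hand side of \eqref{round} is at least $c\,\omega(h_0)$. So it is enough to show that the full sum over $(\mathbb{Z}+\vartheta) \cap I_\infty$ is independent of $\vartheta$, up to $O(e^{-cW} \omega(h_0))$.

Terms with $|h - h_0| \geq \delta W/8$ are of this order, by concavity. For real $h$ with $|h - h_0| \leq \delta W/3$, the formula $|\Gamma(x)/\Gamma(x+iy)|^2 = \prod_{j \geq 0} (1 + y^2/(x+j)^2)$ gives $|\omega(h+iy)| \leq \omega(h) e^{Cy^2/W}$. Integrate $\omega(h) \cot \pi(h - \vartheta)$ around a rectangle with horizontal sides $\im h = \pm\kappa W$ and vertical sides through points of $\mathbb{Z} + \vartheta + \frac12$ next to $h_0 \pm \delta W/4$. On the horizontal sides the cotangent is $\mp i + O(e^{-2\pi\kappa W})$, and for small $\kappa$ the vertical sides are negligible. Hence the sum equals $\int_{I_\infty} \omega + O(e^{-cW} \omega(h_0))$, as required.
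\end{proof}

Call $Q$ \emph{$\eps$-occupied} if each of its elements is within distance $1$ of some $b$ with $n_b^{(1)} \geq \eps W$.

\begin{lemma}
\label{strands}
For $a \ne b$ in $Q$ and $0 < t \leq 1$,
\[
\PP \big( Q \text{ is $\eps$-occupied},\ |\beta_a - \beta_b| > t \big) \leq C_\eps \exp(-c_\eps t^2 W/R) \,.
\]
\end{lemma}

\begin{proof}
Constants may depend on $\eps$. Cut the loops at all $a$- and $b$-junctions. Let $J$ be the number of pieces of colour $1$ leading from an $a$-junction to a $b$-junction. We first show that $J$ is large.

Let $\mathcal{F}$ record everything except the orientations of the segments of colour $1$ and the way they are joined; in particular, it records the junction type at each of their ends. These segments form a multigraph on $\Lambda$ with degrees $2n_v^{(1)}$. Given $\mathcal{F}$, its orientation is uniform among those with equal in- and out-degrees. By Lemma~\ref{rich} and Markov's inequality, outside an event of probability $e^{-cW}$, the following holds whenever $Q$ is $\eps$-occupied: with conditional probability at least $1 - 1/W$, all elements of $Q$ are $\delta$-rich in colour $1$. We work on this event.

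Let $y_j$ count the orientations that are balanced away from $a,b$ and have out-degree $n_a^{(1)} + j$ at $a$. Apply Lemma~\ref{flow} to the segments joining nearest neighbours of $Q$, and sum over the orientations of the other segments. Since $y_1 = y_{-1}$, we get $y_1 \geq (1 - CR/W) \, y_0$.

We can also count orientations by first pairing the segment ends at all $v \ne a,b$ and then orienting the resulting paths and cycles. This gives
\[
\sum_j y_j u^j = \sum_{k \geq 0} p_k \, (2 + u + u^{-1})^k
\]
with $p_k \geq 0$, where $2k$ is the number of paths between $a$ and $b$. Furthermore, $\PP(J = k \mid \mathcal{F})$ is proportional to $p_k \binom{2k}{k}$. Hence
\[
\EE \big[ (J+1)^{-1} \mid \mathcal{F} \big] = 1 - y_1/y_0 \leq CR/W \,.
\]

The generating polynomial of the out-degrees is the product of $u_v + u_{v'}$ over all edges $vv'$ of the multigraph. It has no zero with all variables in the upper half-plane. This property is preserved by differentiating and by setting a variable to zero, unless the result vanishes identically (see \textsc{Borcea}, \textsc{Br\"and\'en} and \textsc{Liggett} \cite{BBL}). So $\sum_j y_j u^j$ has only negative zeros in $\mathbb{C} \setminus \{0\}$, and $\sum_k p_k x^k$ has only real zeros. Thus the law proportional to $4^k p_k$ is that of a sum of independent Bernoulli variables. Let $\bar k$ be its mean.

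The conditional law of $J$ arises from this law by the decreasing tilt $4^{-k} \binom{2k}{k}$, which lies between $c(k+1)^{-1/2}$ and $1$. Jensen's inequality therefore gives $(\bar k + 1)^{-1} \leq CR/W$, and Chernoff's bound gives $\PP(J \leq \bar k/2 \mid \mathcal{F}) \leq C (\bar k + 1)^{1/2} e^{-\bar k/8}$. Altogether,
\begin{equation}
\label{J}
\PP(Q \text{ is $\eps$-occupied},\ J \leq cW/R) \leq C e^{-cW/R} \,.
\end{equation}

Now condition instead on the uncoloured pieces and on $J$. Let $J' \geq J$ be the total number of pieces from $a$ to $b$, and let $n$ be the number from $a$ to $a$. Exactly $k$ of the latter have colour $1$ with probability proportional to $\binom{n}{k} (J+k)! \, (J'-J+n-k)!$. This is a P\'olya urn started from $(J+1, J'-J+1)$. Azuma's inequality for its proportion shows that $|\beta_a - J/J'| > t/2$ has probability at most $Ce^{-ct^2J'}$. The same holds for $\beta_b$, and \eqref{J} completes the proof.
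\end{proof}

The next step removes the condition that $Q$ is occupied.

\begin{proposition}
\label{order}
We have $\lim_{\eps \to 0} \limsup_{L \to \infty} \PP(\min_a n_a^{(1)} < \eps W) = 0$, and $\max_{a,b} |\beta_a - \beta_b| \to 0$ in probability.
\end{proposition}

\begin{proof}
Let $a_0 := (1,\dots,1)$ and $Q_r := \{1,\dots,r\}^d$. For fixed $\eps,t > 0$, with probability tending to $1$,
\begin{equation}
\label{uniform}
\max_{b \in Q_r} |\beta_b - \beta_{a_0}| \leq t \quad\text{for every $r$ such that $Q_r$ is $\eps$-occupied.}
\end{equation}
For $d \geq 2$, this follows from Lemma~\ref{strands} and a union bound, because $W/(R \log N) \to \infty$ by \eqref{width} and \eqref{resistance}. For $d=1$, apply the lemma to the end points of the intervals $[j2^k+1, (j+1)2^k+1]$, with thresholds $ct(2^k/\ell)^{1/4}$. These thresholds add up to at most $t$, and the failure probability is at most $C_\eps\sum_{2^k \leq \ell} (\ell/2^k) \exp(-c_\eps t^2 (W/\ell) (\ell/2^k)^{1/2})$, which tends to $0$.

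By \eqref{many} and (E1), the event $n_{a_0}^{(1)} \geq \eta W$ has probability close to $1$ if $\eta$ is small. On this event $\beta_{a_0} \geq c\eta$. Let $\eps$ be small in terms of $\eta$, and take $t := c\eta/2$. Order $\Lambda$ so that each $Q_r$ is an initial part. Let $\mathcal{E}_b$ be the event that $b$ is the first element with $n_b^{(1)} < \eps W$. On $\mathcal{E}_b$ with $b \ne a_0$, the smallest $Q_r$ containing $b$ is $\eps$-occupied. Then \eqref{uniform} gives $\beta_b \geq c\eta/2$, so $n_b \leq C\eps W/\eta$. Fix a large $K$. By Lemma~\ref{rich} for all blocks, we may then also assume that $|\Omega(b,K) \setminus B| \leq W/K$.

The events $\mathcal{E}_b$ are disjoint and depend only on the loops of colour $1$. By Lemma~\ref{creation}, the probability that all this happens for some $b$ is at most $C_K \eps/\eta + o(1)$. Letting $\eps \to 0$ and then $\eta \to 0$ proves the first assertion. The second now follows from \eqref{uniform}.
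\end{proof}

With $q$ evaluated at $z = \zeta$, define
\[
\Gamma_{ab} := \frac{q(U_a,U_b)}{\rho(U_a) \rho(U_b)} \,, \qquad u_a^{(i)} := \frac{n_a^{(i)}}{\lambda W} \,, \qquad u_a := u_a^{(1)} + u_a^{(2)} \,.
\]

\begin{lemma}
\label{twopoint}
If $\Phi$ is bounded and depends only on the loops of colour $2$, then $\EE[\Gamma_{aa} \Phi] = \EE[u_a^{(1)} \Phi] + o(1)$. For $a \ne b$, we have $\EE \, \Gamma_{ab} \geq \EE \big(u_a^{(1)} u_b^{(1)}\big)^{1/2} - o(1)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{apriori}, paths with at most three vertices contribute $O(W)$ to $\EE \, q(U_a,U_b)$. For a longer path, the required stars at its first two and last two vertices cost a factor $1/16$. Cutting one $a$-junction of colour $1$ thus gives the first assertion.

For each edge $e = (v,v')$ of $\Lambda$, consider the segments of colour $1$ that lie in $V_v$, start at a $v'$-junction, and end at a $v$- or $v'$-junction. These families are disjoint. Let $r_e$ be their number, and let $k_e$ count those ending at a $v$-junction. Condition on everything except the types of these ends and the way the segments of colour $1$ are joined. The numbers $n_v^{(1)}$ are then fixed, as they count starts. Ends and starts of each type balance exactly if $\dv k = \varphi$, for some $\varphi$. The total weight is therefore proportional to $Y(\varphi) \prod_v n_v^{(1)}! \, \lambda_v^{n_v^{(1)}}$.

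If instead $\dv k = \varphi - \one_a + \one_b$, we can join all segments except for one start of type $a$ and one end of type $b$. This multiplies the last product by $(n_b^{(1)}+1)/\lambda_a$. It produces a configuration together with a path from $U_a$ to $U_b$, and no outcome occurs twice. Hence
\[
\EE \bigg[ \frac{Y(\varphi - \one_a + \one_b)}{Y(\varphi)} \cdot \frac{n_b^{(1)}}{\lambda_a} \bigg] \leq \frac{1}{16} \, \EE \, q(U_a,U_b) + O(W) \,.
\]
The same holds with $a,b$ interchanged. By the Cauchy--Schwarz inequality and Lemma~\ref{flow}, for fixed $\delta$,
\[
\EE \, \Gamma_{ab} \geq \EE \Big[ \big(u_a^{(1)} u_b^{(1)}\big)^{1/2} \, Y^*(\varphi)/Y(\varphi) \Big] - o(1) \,.
\]
Here $Y^*(\varphi)/Y(\varphi)$ is at least the conditional probability that all blocks are $\delta$-rich in colour $1$. By Proposition~\ref{order} and Lemma~\ref{rich}, its expectation is arbitrarily close to $1$ for small $\delta$. Since $u_a \leq C$, the lemma follows.
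\end{proof}

\section{The Proof of Theorem \ref{main}}

We first reduce the theorem to the case where only one argument is shifted.

\begin{proposition}
\label{onesided}
Under the assumptions of Theorem \ref{main}, for every $\mu \in \mathbb{R}$,
\[
f\big(\xi, \xi + \tfrac{\mu}{N\varrho}\big) \big/ f(\xi,\xi) = e^{\alpha\mu/\varrho} \cdot 6\,T(\pi\mu) + o(1) \,.
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}]
Put $\xi_\mu := \xi + \mu/(N\varrho)$. Condition \eqref{qve} holds at $\xi_\mu$ with the same $m_x$, so the proposition applies there as well. If $|\mu - \nu| \leq 1/2$, then $T(\pi(\mu-\nu)) > 0$. Applying the proposition at $\xi_\mu$ and at $\xi_\nu$, we then get $f(\xi_\mu,\xi_\mu)/f(\xi_\nu,\xi_\nu) = e^{2\alpha(\mu-\nu)/\varrho} + o(1)$. Finitely many such steps give $f(\xi_\mu,\xi_\mu)/f(\xi,\xi) = e^{2\alpha\mu/\varrho} + o(1)$ for every $\mu$. One more application at $\xi_\mu$ proves \eqref{limit}.

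For \eqref{cumulant}, replace the law of each entry by its mixture with the corresponding Gaussian law, so that the fourth cumulants become $t\kappa_{xy}$, $0 \leq t \leq 1$. Our assumptions hold uniformly in $t$. A pair now has weight $2s_{xy}^2 + t\kappa_{xy}$, so Lemma~\ref{expansion} gives
\[
\frac{d}{dt} \log f(\xi,\xi) = \frac12 \sum_{x \ne y} \kappa_{xy} \|\partial_x \partial_y M\|^2 \,.
\]
By two applications of Lemma~\ref{isometry}, the mean of $\big| \|\partial_x \partial_y M\|^2 - |m_x m_y|^2 \big|$ over any two blocks tends to $0$. Since $\kappa_{xy} = 0$ for $|x-y| > w$, integration yields \eqref{cumulant}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{onesided}]
Introduce the commuting operators
\[
D_x := \frac{\partial_x - \alpha_x}{\rho_x} \,, \quad
\bar D_x := \sum_y P_{xy} D_y \,, \quad
D_a := \sum_{x \in U_a} \frac{\rho_x D_x}{\rho(U_a)} \,, \quad
D := \sum_{x \in V} \frac{\rho_x D_x}{\rho(V)} \,.
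\]
Since $\sum_x \partial_x = N\alpha + N\pi\varrho D$, Lemma~\ref{expansion} and Taylor's formula give
\begin{equation}
\label{taylor}
\frac{f(\xi, \xi + \frac{\mu}{N\varrho})}{f(\xi,\xi)} = e^{\alpha\mu/\varrho} \sum_{j=0}^\infty \frac{(\pi\mu)^j}{j!} \la M, D^j M \ra \,.
\end{equation}
By \eqref{norms}, $\|D^j M\| \leq C^j$. It is therefore enough to find the limit of each term.

We write $\approx$ if the difference of the two sides tends to $0$. If they depend on vertices $x$ or $x,y$, we mean that the modulus of the difference tends to $0$ after averaging each vertex over a block. Below, $\Phi$ is a test function, and $F,G$ arise from $M$ by applying a bounded number of the operators $\bar D_x$, $D_y$, $D_a$, $D_b$, $D$.

\smallskip
\emph{Step 1: Adjoints.}
Expand $F$ and $G$ in terms of the $\partial_I M$. By \eqref{norms}, the norms of the terms have a bounded sum (on average in $y$), even if each coefficient is maximized over $x$ in its block. Hence Lemma~\ref{isometry} gives
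\begin{equation}
\label{iso}
\la \partial_x F, \Phi \, \partial_x G \ra \approx |m_x|^2 \la F, \Phi G \ra \,.
\end{equation}
By \eqref{rec} and \eqref{qve2}, we may make the replacement
\begin{equation}
\label{replace}
|m_x|^2 \, \one_{\{x \in B\}} \, G \quad\longrightarrow\quad \partial_x (\alpha_x - \rho_x \bar D_x) G
\end{equation}
in scalar products with $\Phi F$ or $\Phi \, \partial_x F$. Indeed, \eqref{rec} applies to $\partial_I M$ unless $x \in I$, and those terms contribute $O(W^{-1/2})$ on average. Since $\partial_x F$ vanishes unless $x \in B$, \eqref{replace} and \eqref{iso} imply
\begin{equation}
\label{adjoint}
\la D_x F, \Phi G \ra \approx - \la F, \Phi \bar D_x G \ra \,.
\end{equation}

\smallskip
\emph{Step 2: Local averages agree.}
The matrix $\mathcal{G}_{xy} := \la D_x M, D_y M \ra$ is positive semidefinite with trace at most $CN$. Using \eqref{adjoint} twice, we get $\mathcal{G} \approx P^2 \mathcal{G}$. Hence $\mathcal{G} \approx P^{2k} \mathcal{G} (P^{2k})^T$ for fixed $k$.

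Let $A$ be a matrix with zero row sums and entries $O(1/W)$, vanishing beyond a bounded block distance. Since $(P^2)_{xy} \geq c/W$ on each $U_a$, we have
\[
\sum_x (A\phi)_x^2 \leq C \sum_{x,y} \varpi_x (P^2)_{xy} (\phi_x - \phi_y)^2 \qquad (\phi \in \mathbb{R}^V) \,.
\]
The spectral theorem for $P$ gives $\|AP^{2k}\|^2 \leq C/k$. Thus $N^{-1} \operatorname{tr} (A\mathcal{G}A^T) \leq C/k + o(1)$ for every $k$, so $N^{-1} \sum_x \|\sum_y A_{xy} D_y M\|^2 \to 0$.

It follows that all but $o(|\Lambda|)$ elements $a$ of $\Lambda$ are \emph{regular}, in the sense that $\|\bar D_x M - D_a M\| \approx 0$ on all blocks within distance $w$ of $U_a$, uniformly in regular $a$. From now on, let $a$ and $b$ be regular. By \eqref{adjoint}, for $x \in V_a$,
\begin{equation}
\label{rule}
\la M, \Phi D_x G \ra \approx \la M, \Phi \bar D_x G \ra \approx \la M, \Phi D_a G \ra \approx - \la D_a M, \Phi G \ra \,.
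\end{equation}

\smallskip
\emph{Step 3: Identities for the density of the loops.}
Let $\tau_a^{(i)}$ be the mean over $x \in V_a$ of $|m_x/\rho_x|^2$ times the indicator that $x$ lies on a loop of colour $i$. Put $\tau_a := \tau_a^{(1)} + \tau_a^{(2)}$. Polynomials in these variables and in $u_a^{(i)},u_b^{(i)}$ are test functions. Write $\partial_x = \alpha_x + \rho_x D_x$ in \eqref{replace}, and apply \eqref{rule} to one operator at a time. This gives
\[
|m_x|^2 \la M, \Phi \one_{\{x \in B\}} G \ra \approx \la M, \Phi (\alpha_x^2 - \rho_x^2 D_a^2) G \ra \,.
\]
Points and pairs cover a negligible part of $V_a$, by Lemma~\ref{rich}. For $G$ independent of $x$, averaging over $x$ therefore yields
\begin{equation}
\label{ode}
\la M, \Phi D_a^2 G \ra \approx \la M, \Phi (\tau_a - 1) G \ra \,.
\end{equation}
In particular, $\la D_a M, \Phi D_a M \ra \approx \EE[(1 - \tau_a) \Phi]$.

The left-hand side of \eqref{cd} is unchanged if constants are added to $\partial_x$ and $\partial_y$. Hence
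\begin{equation}
\label{gamma}
\EE[\Gamma_{ab} \Phi] = \la D_a M, \Phi D_b M \ra - \la M, \Phi D_a D_b M \ra \approx 2 \la D_a M, \Phi D_b M \ra \,.
\end{equation}
Now let $\Phi$ depend only on the loops of colour $2$. A loop of colour $1$ through $x$ amounts to a path in $V \setminus x$ between two different vertices $y,y'$, with the extra weight $s_{xy} s_{xy'}$. Including the terms $y = y'$ adds $O(1/W)$ on average. By \eqref{cd}, the expectation of $\Phi$ on the event that $x$ lies on such a loop is
\[
\approx (S\rho)_x^2 \big( \la \partial_x \bar D_x M, \Phi \, \partial_x \bar D_x M \ra - \la \partial_x M, \Phi \, \partial_x \bar D_x^2 M \ra \big)
\approx \frac{2\rho_x^2}{|m_x|^2} \la D_a M, \Phi D_a M \ra \,,
\]
where we used \eqref{qve2}, \eqref{iso} and \eqref{rule}. Together with Lemma~\ref{twopoint}, this shows that for such $\Phi$,
\begin{equation}
\label{three}
\EE[u_a^{(1)} \Phi] \approx \EE[\tau_a^{(1)} \Phi] \approx 2 \, \EE[(1 - \tau_a) \Phi] \,.
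\end{equation}

\smallskip
\emph{Step 4: The law of the density.}
We claim that $\Theta^{(1)} - \beta_a \Theta \to 0$ in probability for each $\Theta \in \{u_a, u_b, \tau_a\}$. For $u_a$ this is trivial, and for $u_b$ it follows from Proposition~\ref{order}.

For $\tau_a$, condition on the uncoloured $a$-excursions and on the uncoloured loops without $a$-junctions. The latter are coloured by independent fair coins. Suppose that these loops together, or a single excursion, cover $\eps W$ vertices of $V_a$. By (E1), with conditional probability at least $c_\delta$, colour $1$ then covers $\eps W/2$ vertices of $V_a$ while $n_a^{(1)} < \delta W$. For small $\delta$ this is exponentially unlikely, by Lemma~\ref{rich}. So the supposition has probability $o(1)$, and the claim follows from (E1) and Chebyshev's inequality.

By (E1) and \eqref{many}, $\beta_a$ is asymptotically uniform on $[0,1]$ and independent of $(u_a,u_b,\tau_a)$. Taking $\Phi = u_a^{(2)} - \tau_a^{(2)}$ in \eqref{three}, we get $\EE(u_a - \tau_a)^2 \to 0$. Taking $\Phi = (u_b^{(2)})^k$ then gives
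\[
\frac{\EE[u_a u_b^k]}{(k+1)(k+2)} \approx \frac{2 \, \EE[(1-u_a) u_b^k]}{k+1} \,,
\qquad\text{that is,}\qquad
\EE[u_a u_b^k] \approx \frac{2k+4}{2k+5} \, \EE[u_b^k] \,.
\]
For $b = a$, this recursion determines all limiting moments:
\begin{equation}
\label{moments}
\EE[\tau_a^k] \approx \EE[u_a^k] \approx \frac32 \int_0^1 (1-t^2)^{k+1} \, dt \,.
\end{equation}
For $k = 1$ and general $b$, it shows that $\EE(u_a - u_b)^2 \to 0$.

\smallskip
\emph{Step 5: Conclusion.}
By Step 3 and \eqref{moments}, $\|D_a M\|^2 \approx \EE(1 - \tau_a) \approx 1/5$. By \eqref{gamma}, Lemma~\ref{twopoint} and Step 4,
\[
2 \la D_a M, D_b M \ra \geq \EE[\beta_a u_a] - o(1) = \tfrac25 - o(1) \,.
\]
Hence $\|D_a M - D_b M\| \to 0$, uniformly in regular $a,b$. Fix a regular $a$. Then $N^{-1} \sum_x \|\bar D_x M - D_a M\| \to 0$, the irregular blocks being negligible by \eqref{norms}. By \eqref{adjoint}, the quantity $\la M, \Phi D G \ra$ may thus be added to the chain \eqref{rule}.

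With $G = M$, that chain gives $\la M, \Phi DM \ra \approx 0$. It also allows us to replace $D_a$ by $D$ in \eqref{ode}, so that
\[
\la M, \Phi D^{j+2} M \ra \approx \la M, \Phi (\tau_a - 1) D^j M \ra
\]
for every polynomial $\Phi$ in $\tau_a$. By induction and \eqref{moments},
\[
\la M, D^{2j+1} M \ra \to 0 \,, \qquad
\la M, D^{2j} M \ra \approx \EE(\tau_a - 1)^j \to \frac32 \int_0^1 (-t^2)^j (1-t^2) \, dt \,.
\]
The series in \eqref{taylor} therefore converges to
\[
\frac32 \int_0^1 (1-t^2) \cos(\pi\mu t) \, dt = 6\,T(\pi\mu) \,,
\]
which proves the proposition.
\end{proof}

\begin{thebibliography}{DYYY}

\bibitem[AEK]{AEK} O. Ajanki, L. Erd\H{o}s, T. Kr\"uger: Universality for general Wigner-type matrices. \emph{Probab. Theory Related Fields} \textbf{169} (2017), 667--727.

\bibitem[BBL]{BBL} J. Borcea, P. Br\"and\'en, T. M. Liggett: Negative dependence and the geometry of polynomials. \emph{J. Amer. Math. Soc.} \textbf{22} (2009), 521--567.

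\bibitem[BS]{BS} A. Borodin, E. Strahov: Averages of characteristic polynomials in random matrix theory. \emph{Comm. Pure Appl. Math.} \textbf{59} (2006), 161--253.

\bibitem[BH]{BH} E. Br\'ezin, S. Hikami: Characteristic polynomials of real symmetric random matrices. \emph{Comm. Math. Phys.} \textbf{223} (2001), 363--382.

\bibitem[DYYY]{DYYY} S. Dubova, F. Yang, H.-T. Yau, J. Yin: Delocalization of non-mean-field random matrices in dimensions $d \geq 3$. arXiv:2507.20274.

\bibitem[GG]{GG} C. D. Godsil, I. Gutman: On the matching polynomial of a graph. In: \emph{Algebraic Methods in Graph Theory}, North-Holland, 1981, 241--249.

\bibitem[GK]{GK} F. G\"otze, H. K\"osters: On the second-order correlation function of the characteristic polynomial of a Hermitian Wigner matrix. \emph{Comm. Math. Phys.} \textbf{285} (2009), 1183--1205.

\bibitem[HL]{HL} O. J. Heilmann, E. H. Lieb: Theory of monomer-dimer systems. \emph{Comm. Math. Phys.} \textbf{25} (1972), 190--232.

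\bibitem[KS]{KS} J. P. Keating, N. C. Snaith: Random matrix theory and $\zeta(1/2+it)$. \emph{Comm. Math. Phys.} \textbf{214} (2000), 57--89.

\bibitem[K\"o]{Ko} H. K\"osters: On the second-order correlation function of the characteristic polynomial of a real symmetric Wigner matrix. \emph{Electron. Commun. Probab.} \textbf{13} (2008), 435--447.

\bibitem[LY]{LY} X. Lai, F. Yang: Localization lengths for two-dimensional random band matrices: exponential lower bounds. arXiv:2609.24426.

\bibitem[LP]{LP} R. Lyons, Y. Peres: \emph{Probability on Trees and Networks}. Cambridge University Press, 2016.

\bibitem[PS]{PS} A. Patrascioiu, E. Seiler: Phase structure of two-dimensional spin models and percolation. \emph{J. Stat. Phys.} \textbf{69} (1992), 573--595.

\bibitem[SS]{SS} M. Salmhofer, E. Seiler: Proof of chiral symmetry breaking in strongly coupled lattice gauge theory. \emph{Comm. Math. Phys.} \textbf{139} (1991), 395--432.

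\bibitem[Sh1]{Sh1} T. Shcherbina: On the correlation function of the characteristic polynomials of the Hermitian Wigner ensemble. arXiv:1006.2536.

\bibitem[Sh2]{Sh2} T. Shcherbina: Universality of the second mixed moment of the characteristic polynomials of the 1D band matrices: real symmetric case. arXiv:1410.3084.

\bibitem[Sh3]{Sh3} T. Shcherbina: Transfer matrix approach for the real symmetric 1D random band matrices. arXiv:2011.13457.

\bibitem[YY]{YY} H.-T. Yau, J. Yin: Delocalization of one-dimensional random band matrices. arXiv:2501.01718.

\end{thebibliography}

\end{document}
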